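\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bone}{\mathbf{1}}
\DeclareMathOperator{\mst}{mst}
\DeclareMathOperator{\diam}{diam}

\title{Equilibrium Cut Metrics, Unweighted Cut Sparsifiers,\\ and the Proportional Splitting Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the edges of any $k$-edge-connected graph can be split into two sets, each containing a $\frac12\pm O(\log^{5/4}(k)/\sqrt k)$ fraction of every cut. The error is independent of the number of vertices, and it is optimal up to the logarithmic factor. This proves the proportional splitting hypothesis of Klein, Olver, and Yeoh and an earlier conjecture of DeVos. It also gives the splitting hypothesis of Bang-Jensen and Yeo up to a lower-order term, and it implies the existence of $O(1/k)$-thin spanning trees.

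The new ingredient is an equilibrium among prices on cuts. A price vector defines a metric, and the metric sorts the edges into two kinds. Edges of the first kind can be given small effective resistance cheaply, and we split them by the Kadison--Singer theorem. Edges of the second kind lie sparsely along curves, and we split them by discrepancy bounds for paths in a tree. At a fixed point of the prices, one such division works for all cuts at once.
\end{abstract}

\section{Introduction}\label{sec:intro}
In the cut splitting problem we are given an undirected graph $G=(V,E)$ with $n\ge2$ vertices and possibly parallel edges. We want a set of edges that contains about half of every cut. For $F\subseteq E$ and a cut $\emptyset\ne S\subsetneq V$, let $F(S)$ be the number of edges of $F$ with exactly one endpoint in $S$.

\begin{definition}
A set $F\subseteq E$ is an $\alpha$-splitter of $G$ if $|F(S)-E(S)/2|\le\alpha\cdot E(S)$ for every cut $S$.
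\end{definition}

If $G$ is $k$-edge-connected, Karger's sampling theorem \cite{Kar99} shows that a uniformly random $F$ is an $O(\sqrt{\log(n)/k})$-splitter. This says nothing when $k\ll\log n$.

\paragraph{Thin Trees.}
The one-sided version of the question is now well understood. A spanning tree $T$ is $\alpha$-thin if $T(S)\le\alpha\cdot E(S)$ for every cut. Goddyn conjectured that high edge connectivity forces a thin tree, regardless of $n$. Asadpour et al.\ \cite{AGMOS10} obtained thinness $O(\log n/(k\log\log n))$ and applied it to the Asymmetric Traveling Salesman Problem. Anari and Oveis Gharan \cite{AO15} improved this to $\mathrm{poly}(\log\log n)/k$. Building on their work, two recent manuscripts of OpenAI \cite{Ope26a,Ope26b} obtain the optimal bound $O(1/k)$ and a polynomial time construction.

\paragraph{Splitting Hypotheses.}
A thin tree has to be small in each cut, but it only needs one edge there. The two-sided question was posed after the thin tree conjecture had been settled.

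\begin{conjecture}[{Klein, Olver, and Yeoh \cite[Conjecture 1.3]{KOY26}}]\label{conj}
For every $\alpha>0$ there is a $k$ such that every $k$-edge-connected graph has an $\alpha$-splitter.
\end{conjecture}

In 2007 DeVos conjectured the case $\alpha=1/6$. The statement was open for every $\alpha<1/2$; see \cite[Conjecture 1.4]{KOY26}.

A related problem asks only for connectivity. Let $f(k_1,k_2)$ be the least edge connectivity that guarantees a partition of $E$ into a $k_1$-edge-connected and a $k_2$-edge-connected spanning subgraph. Bang-Jensen and Yeo \cite{BJY04} conjectured that $f(k,k)\le2k+O(1)$. The best known bound was $3k+o(k)$, derived in \cite{KOY26} from the methods of \cite{Ope26a}.

\paragraph{Summary of our Contribution.}
We prove Conjecture~\ref{conj} with a nearly optimal dependence of $\alpha$ on $k$. The proof does not use the thin tree theorems of \cite{AO15,Ope26a}, and it implies their existence statements.

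\subsection{Spectral Splitting}
The theorem of Marcus, Spielman, and Srivastava \cite{MSS15} gives a good splitter when all edges have small effective resistance (see also \cite{HO14}). Edge connectivity does not imply this condition. The idea of \cite{AO15} is to measure resistance in a \emph{shortcut matrix}, a positive definite matrix that is dominated by the Laplacian of $G$ on indicator vectors of cuts. The edges of small resistance can then be made highly connected. This is enough for thin trees, because the other edges may be discarded.

A splitter has to account for every edge, and here the method meets a barrier. Take a path of length $2^h$ with $k$ copies of each edge, and add an edge across every dyadic interval. It is shown in \cite[Section 5.1]{AO15} that for $h\ge k+1$, every shortcut matrix leaves some cut with average resistance $\Omega(1)$. Yet this graph is easy to split: alternate the long edges level by level. We show, roughly, that edges lying sparsely along curves, as in this example, are the only obstacle to the spectral method, and that they can always be split combinatorially.

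\subsection{Our Contribution}
For $k\ge2$ let $\gamma(k)=\log^{5/4}(k)/\sqrt k$.

\begin{theorem}[Main]\label{thm:main}
Any $k$-edge-connected graph with $k\ge2$ has an $O(\gamma(k))$-splitter.
\end{theorem}

Any splitter of the complete graph on $k+1$ vertices has $\alpha=\Omega(1/\sqrt k)$, so the exponent of $k$ is optimal. We prove this, and the following consequences, in Appendix~\ref{app}. For $x\in[0,1]^E$, let $x(S)$ be the sum of $x_e$ over the cut $S$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] If $x\in[0,1]^E$ has $x(S)\ge k\ge2$ for every cut, then some $F\subseteq E$ has $F(S)=(1\pm O(\gamma(k)))\,x(S)$ for every cut.
\item[(b)] Let $G$ be $k$-edge-connected and let $p$ be a power of two such that $k/p$ exceeds a universal constant. Then $E$ has a partition into $p$ sets $F$, each with $F(S)=(1\pm O(\gamma(k/p)))\,E(S)/p$ for every cut.
\item[(c)] For $1\le k_1\le k_2$ we have $f(k_1,k_2)\le k_1+k_2+O(\sqrt{k_1}\log^{5/4}(2k_1))$.
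\end{enumerate}
\end{corollary}

Part (a) is the conclusion of Karger's theorem with no dependence on $n$. Part (b) with $k/p$ a large constant partitions $E$ into $\Omega(k)$ connected spanning subgraphs, each with a $\Theta(1/k)$ fraction of every cut. Each of them contains an $O(1/k)$-thin tree. Part (c) gives $f(k,k)=2k+o(k)$.

We fall short in three ways. We expect $O(1/\sqrt k)$ to be the true bound in Theorem~\ref{thm:main}, but we could not remove the logarithm. Part (c) does not reach the additive constant conjectured in \cite{BJY04}. Finally, unlike \cite{Ope26b}, our proof gives no polynomial time algorithm.

\subsection{Main Components of the Proof}

\paragraph{Equilibrium Prices.}
Nonnegative prices on cuts define a metric $d$. From $d$ we build a weighted graph, called a certificate, which is meant to bound the error on each cut. We only prove that its total length in $d$ is small. The market equilibrium argument of Gale, Nikaido, and Debreu \cite{Deb56} then gives a mixture of certificates, for nearly equal metrics, that is small on every cut. The use of cut metrics as dual objects comes from \cite{AO15}. A fixed point of interpolated responses is also central to \cite{Ope26a}, where the variable is the shortcut matrix.

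\paragraph{Cell Systems.}
We show that any finite metric has a short linear order in which most balls, at all scales, lie in intervals of comparable diameter. The exceptions have total radius at most a constant times the minimum spanning tree. This is in the spirit of Jones's traveling salesman theorem \cite{Jon90}, and the scale-by-scale charging resembles the analysis of light spanners in \cite{CW18}. Edges near exceptional or overloaded places are handled spectrally.

\paragraph{Narrow Cuts.}
The remaining edges are grouped into blocks. Within a block, the cuts that the orders of the mixture cross fewer than $3/2$ times on average form a laminar family; the same observation for tree packings appears in \cite[Lemma 3.5]{KOY26}. We balance these cuts almost perfectly, and we charge the error on other cuts to their extra crossings.

\subsection{Organization}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:overview} defines cell systems and certificates and states three propositions about them. Section~\ref{sec:main} derives the main theorem, and Sections~\ref{sec:cells}--\ref{sec:sign} prove the three propositions.

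\section{Preliminaries}\label{sec:prelim}
Logarithms have base 2, and $a\lesssim b$ means $a\le Cb$ for a universal constant $C$. A weighted graph $W$ assigns nonnegative weights to pairs of vertices, and $W(S)$ is the weight crossing $S$. An edge set is a weighted graph with unit weights. For $e=\{u,v\}$ let $b_e=\pm(\bone_u-\bone_v)$. The Laplacian $L_W=\sum_eW_eb_eb_e^\intercal$ satisfies $\bone_S^\intercal L_W\bone_S=W(S)$.

A \emph{signing} of an edge set $A$ is a map $\sigma:A\to\{\pm1\}$, and $\sigma_A(S)$ is the sum of the signs of the edges of $A$ crossing $S$.

For a metric $d$ on $V$, we write $B(x,r)$ for the closed ball, $\mst(d)$ for the length of a minimum spanning tree, and $d(W)=\sum_eW_e\,d(e)$.

\subsection{Facts from Linear Algebra and Discrepancy Theory}
We use three known results. The first is a refinement of \cite{MSS15}.

\begin{theorem}[\cite{KLS20}]\label{thm:kls}
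For any finite family of vectors $u_e$ there are signs with $\|\sum_e\sigma_eu_eu_e^\intercal\|\le4\|\sum_e(u_eu_e^\intercal)^2\|^{1/2}$.
\end{theorem}

\begin{theorem}[\cite{KW60}]\label{thm:kw}
If finitely many vectors $u_e$ span a space of dimension $m$, there are weights $\mu_e\ge0$ of sum $m$ such that $u_fu_f^\intercal\preceq\sum_e\mu_eu_eu_e^\intercal$ for every $f$.
\end{theorem}

\begin{theorem}[\cite{Ban98}]\label{thm:ban}
For any finite family of vectors $u_e$ of norm at most $1/5$, and any closed convex set of standard Gaussian measure more than $1/2$, some signed sum $\sum_e\sigma_eu_e$ lies in the set.
\end{theorem}

\begin{lemma}\label{lem:spectral}
If $b_eb_e^\intercal\preceq L_D$ for all $e\in A$ and $\eps>0$, then $A$ has a signing with $|\sigma_A(S)|\le4\eps A(S)+4D(S)/\eps$ for every cut.
\end{lemma}
\begin{proof}
Let $X=L_D+\eps^2L_A$ and $u_e=X^{\dagger/2}b_e$. Then $\|u_e\|\le1$ and $\sum_eu_eu_e^\intercal\preceq\eps^{-2}I$. Theorem~\ref{thm:kls} gives signs with $\pm\sum_e\sigma_eb_eb_e^\intercal\preceq(4/\eps)X$. Evaluate both sides at $\bone_S$.
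\end{proof}

\subsection{Background in Graph Theory}

\begin{fact}\label{fact:mst}
If $Z(S)\ge1$ for every cut, then $\mst(d)\le2d(Z)$ for every metric $d$.
\end{fact}
\begin{proof}
Let $p(t)$ be the number of components formed by the pairs at distance at most $t$. Then $\mst(d)=\int_0^\infty(p(t)-1)\,dt$. When $p(t)\ge2$, the pairs at distance more than $t$ have $Z$-weight at least $p(t)/2$.
\end{proof}

The next lemma is the iterated rounding argument of \cite{KPP14} (see also \cite{BPRS13}).

\begin{lemma}\label{lem:paths}
Any finite family of paths in a tree can be signed so that the signs of the paths through each tree edge sum to at most $7$ in absolute value.
\end{lemma}
\begin{proof}
Give each path a variable in $[0,1]$, initially $1/2$. If $m$ paths use a tree edge, constrain their sum to lie in $[\lfloor m/2\rfloor,\lceil m/2\rceil]$. Repeatedly move to a vertex of the polytope, fix the integral variables, and drop every constraint with at most three fractional variables. If all variables become integral, each sum is within $3.5$ of $m/2$, as required.

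Otherwise we reach a vertex with $p>0$ fractional variables at which nothing can be dropped. Choose $p$ tight constraints that are independent on these variables, and contract all other tree edges. The resulting tree has $p$ edges; say it has $a$ leaves and $b$ nodes of degree two. Then $p+1\le2a+b-2$.

At least four fractional paths end at each leaf. At a node of degree two, at least one fractional path uses exactly one of the two edges, by independence. There cannot be just one, since the two tight sums differ by an integer. Counting ends of fractional paths gives $2p\ge4a+2b$, a contradiction.
\end{proof}

\section{Overview of Our Approach}\label{sec:overview}
Fix a graph $G=(V,E)$, not necessarily connected, and $0<\eps\le1/2$. We use the parameters
\[
\lambda=\log(1/\eps),\qquad M=\eps^{-3},\qquad \eta=\lambda^{3/2},\qquad \Theta=\eta/\eps,
\]
and the universal constants
\[
c=1400,\qquad R=56c,\qquad R'=40cR,\qquad K=100R'.
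\]

\subsection{Cell Systems}
A \emph{scale} of a metric $d$ is a number $r=2^j\le4\diam(V)$ with $j\in\mathbb Z$.

\begin{definition}
A \emph{cell system} for $d$ is a linear order of $V$ together with, for each scale $r$, a partition of $V$ into intervals of diameter at most $3r$, called \emph{$r$-cells}. The partitions at smaller scales refine those at larger scales.

A vertex $x$ is \emph{$r$-regular} if $B(x,Kr)$ meets at most $cK$ of the $r$-cells and, for each $s\in[r,Kr]$, the ball $B(x,s)$ lies in an interval of diameter at most $cs$.
\end{definition}

Let $P$ be the path that joins consecutive vertices of the order.

\begin{proposition}\label{prop:cells}
Every metric $d$ on $V$ has a cell system with the following properties.
\begin{enumerate}
\item[(i)] $d(P)\lesssim\mst(d)$.
\item[(ii)] If $m_r$ is the number of $r$-cells with a vertex that is not $r$-regular, then $\sum_rr\,m_r\lesssim\mst(d)$.
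\item[(iii)] Let $q\ge1$ be an integer and let $\cE_r$ be any set of $r$-cells, for each $r$. If $n_s$ is the number of $s$-cells inside a member of some $\cE_r$ with $s\le r\le2^qs$, then
\[
\textstyle\sum_ss\,n_s\lesssim q\big(\mst(d)+\sum_rr|\cE_r|\big).
\]
\end{enumerate}
\end{proposition}

\subsection{Certificates}
Fix a metric $d$ and a cell system for it. A scale $r$ \emph{fits} an edge $e$ if $r/4<d(e)\le2r$. The \emph{$r$-load} of a vertex $x$ is the sum of $\sqrt{d(f)/r}$ over the edges $f$ that have $d(f)>r/4$ and an endpoint in $B(x,Kr/2)$.

A vertex is \emph{$r$-good} if it is $r$-regular and its $r$-load is at most $M$. An edge is \emph{good} if, for every scale $r$ that fits it, at least one of its endpoints is $r$-good. Otherwise it is \emph{bad}.

We give each $r$-cell $X$ a weight $\omega(X)$. If $X$ has a vertex that is not $r$-regular, then $\omega(X)=1$. Otherwise $\omega(X)$ is $1/\Theta$ times the number of edges that $r$ fits and that have an endpoint within distance $Kr/2$ of $X$.

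We then form a weighted graph $W$. For each scale $r$ and each $r$-cell $X$, add weight $\omega(X)$ to the pair formed by the first and last vertices of $X$. Also add weight $\omega(X)$ to the pair formed by the last vertex of $X$ and its successor in the order, provided their distance is at most $r$.

\begin{definition}
A \emph{certificate} for $d$ is a weighted graph
\[
\Phi=\eps^{-1}D+\lambda\Theta P+\eta W,
\]
where $P$ and $W$ come from a cell system for $d$, and $D$ is a weighted graph with $b_eb_e^\intercal\preceq L_D$ for every bad edge $e$ of that system.
\end{definition}

The next two propositions say that certificates are cheap, and that a mixture of certificates for nearby metrics is realized by a single signing.

\begin{proposition}\label{prop:price}
Every metric $d$ has a certificate with $d(\Phi)\lesssim\eps\,d(E)+\lambda\Theta\mst(d)$.
\end{proposition}

\begin{proposition}\label{prop:sign}
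Let $d$ be a metric and $i$ a random index with finitely many values. Suppose that each $\Phi_i$ is a certificate for a metric $d_i$ with $d/2\le d_i\le2d$. Then $E$ has a signing with $|\sigma_E(S)|\lesssim\eps E(S)+\mE\,\Phi_i(S)$ for every cut.
\end{proposition}

\subsection{Main Technical Theorem}
We prove a statement in which the connectivity is supplied by a second graph.

\begin{theorem}[Main Technical]\label{thm:tech}
Let $G=(V,E)$ be any graph and $Z$ a weighted graph on $V$ with $Z(S)\ge1$ for every cut. For any $0<\eps\le1/2$ there is a signing of $E$ such that, for every cut,
\[
|\sigma_E(S)|\lesssim\eps\,E(S)+\frac{\log^{5/2}(1/\eps)}{\eps}\,Z(S).
\]
\end{theorem}

\section{Proof of the Main Theorem}\label{sec:main}
Theorem~\ref{thm:main} is trivial for bounded $k$. For large $k$, apply Theorem~\ref{thm:tech} with $Z=E/k$ and $\eps=\gamma(k)$, and let $F$ be the set of positive edges. So it suffices to derive Theorem~\ref{thm:tech} from the propositions above.

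For vectors $y,g$ indexed by cuts, let $y\cdot g=\sum_Sy_Sg(S)$. A strictly positive $y$ defines the metric
\[
d_y(u,v)=\sum_Sy_S\,|\bone_S(u)-\bone_S(v)|,
\]
and $d_y(\Phi)=y\cdot\Phi$ for every weighted graph $\Phi$. Let $w(S)=C(\eps E(S)+\lambda\Theta Z(S))>0$. If the constant $C$ is large enough, Proposition~\ref{prop:price} and Fact~\ref{fact:mst} give each $d_y$ a certificate $\Phi_y$ with $y\cdot\Phi_y\le y\cdot w$.

Let $\Delta$ be the simplex $\{y\ge0:y\cdot w=1\}$, and fix a strictly positive $u\in\Delta$. For $y\in\Delta$ we have $y\cdot\Phi_{y+u}\le(y+u)\cdot w=2$. So $y$ has an open neighborhood in $\Delta$ whose points $y'$ satisfy
\[
y'\cdot\Phi_{y+u}<3\qquad\text{and}\qquad\tfrac12d_{y'+u}\le d_{y+u}\le2d_{y'+u}.
\]
Cover $\Delta$ by finitely many such neighborhoods, with centers $y^i$. Let $\phi_i$ be a continuous partition of unity subordinate to the cover, and put
\[
g_y=\sum_i\phi_i(y)\,\Phi_{y^i+u}-3w.
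\]
Then $g_y$ is continuous in $y$, and $y\cdot g_y<0$ on $\Delta$.

Write $g^+$ for the coordinatewise positive part of $g$. By Brouwer's theorem, the map that sends $y$ to the multiple of $y+g_y^+$ in $\Delta$ has a fixed point $y$. If $g_y^+\ne0$, then $y$ is a positive multiple of $g_y^+$, which gives $y\cdot g_y>0$. Hence $g_y\le0$.

Now choose $i$ with probability $\phi_i(y)$, and set $d=d_{y+u}$, $d_i=d_{y^i+u}$ and $\Phi_i=\Phi_{y^i+u}$. The hypothesis of Proposition~\ref{prop:sign} holds, and $\mE\,\Phi_i(S)\le3w(S)$ for every cut. Since $\lambda\Theta=\lambda^{5/2}/\eps$, Theorem~\ref{thm:tech} follows. \qed

\section{Construction of Cell Systems}\label{sec:cells}
In this section we prove Proposition~\ref{prop:cells}. We first modify a minimum spanning tree so that it rarely has two long strands running side by side. We then read the order off the new tree. Trees have edge lengths and are viewed as continua. The \emph{projection} of a point on a subtree is the nearest point of the subtree.

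\subsection{Merging Parallel Strands}

\begin{lemma}\label{lem:tree}
There is a tree $T\supseteq V$ of length $O(\mst(d))$ whose path metric $\rho$ satisfies $\rho\ge d$ on $V$, and there are finite sets $N_r\subseteq T$, indexed by the integer powers $r$ of $16$, such that:
\begin{enumerate}
\item[(a)] $\sum_rr|N_r|\lesssim\mst(d)$;
\item[(b)] if $x,x'\in V$ have $d(x,x')\le r$, and both have $\rho$-distance more than $42r$ from $N_r$, then $\rho(x,x')\le42r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a minimum spanning tree $T$, rooted at a vertex $o$. We maintain a subtree containing $o$, the \emph{core}, which is initially all of $T$. Its \emph{special} points are $o$, its leaves, and its branch points.

We perform one step for each $r=r_0,16r_0,\dots$, where $r_0$ is a power of $16$ below all distances. We stop when the core is $\{o\}$. At the start of step $r$, every point of $T$ will be within $r$ of the core. During the step, a point of the core is \emph{free} if it is more than $20r$ from all current special points. The step has two parts.

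\emph{Swapping.} Suppose that $x,x'\in V$ have $d(x,x')\le r$, and that their projections $p,p'$ on the core are free and more than $40r$ apart. Add an edge of length $3r$ between $p$ and $p'$ to $T$ and to the core. Then cut the old path from $p'$ to $p$ at distance $10r$ from $p'$. The cut point becomes two copies, and anything else located there stays with one of them. Repeat while possible.

Each swap leaves a pendant arc of length $10r$ below $p'$. Both ends of this arc are special, so later swaps in the step do not touch it. These arcs are therefore disjoint parts of the core as it was at the start of the step, and swapping terminates.

\emph{Trimming.} Delete from the core, but not from $T$, every point other than $o$ whose subtree in the core has height less than $11r$. This deletes all the pendant arcs. Every point of $T$ is now within $12r$ of the core, as the next step requires.

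The deleted parts are disjoint, and each swap adds length $3r$ and causes length $10r$ to be deleted. So $T$ has length at most $\frac{10}{7}\mst(d)$ after every step, and the process stops.

To see that $\rho\ge d$, embed $(V,d)$ isometrically in $\ell_\infty$ and extend the embedding linearly over the edges of $T$. The extension remains $1$-Lipschitz, because the images of $p$ and $p'$ are within $3r$ in every swap.

Let $N_r$ consist of the special points at the end of the swapping in step $r$, together with both copies of the cut points of all later steps. If there is no step $r$, let $N_r=\emptyset$; then (b) is immediate.

For (b), consider the end of the swapping in step $r$. Either $x$ and $x'$ are joined by a path of length at most $42r$, or one of them is joined to a special point by such a path. If the path is cut later, its initial part ends at a copy of a cut point. This proves (b).

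For (a), note that after the trimming in step $r$, every leaf of the core other than $o$ has its own deleted path of length $11r$ below it. Each swap creates four special points. So, for $r>r_0$, the number of special points in step $r$ is $O(1/r)$ times the length deleted in steps $r/16$ and $r$. The first step has at most $2n$ further special points, and $nr_0\lesssim\mst(d)$. Finally, a cut point of step $r'$ contributes $O(r')$ to the sum in (a) over all earlier steps.
\end{proof}

\subsection{Ordering the Tree}
Decompose $T$ into descending paths by always continuing into a deepest branch. A path $\pi$, together with everything that hangs from it below its top, then has height equal to its length $|\pi|$.

Order $V$ as follows. Walk down the path that starts the decomposition at $o$. At each point, list the point if it is in $V$. Then recursively traverse the other paths that start there, shortest first, and continue. This is a depth-first order, so (i) holds.

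Fix a scale $r$. A path is \emph{long} if $|\pi|\ge r$. The \emph{skeleton} is the subtree formed by $o$ and the long paths, and every point of $T$ is within $r$ of it. Divide each long path at the multiples of $r$ from its top, and at the tops of the long paths that start on it. This gives \emph{segments}, each of which includes its lower end but not its upper end. The root $o$ is a segment by itself.

An $r$-cell is the set of vertices whose projection on the skeleton lies in a given segment; empty cells are ignored. By the choice of the order, cells are intervals. They have $\rho$-diameter at most $3r$, and they are nested as $r$ varies.

\paragraph{Proof of (iii).}
For $s\le r$, an $r$-cell contains at most $r/s+\sum_\pi(|\pi|/s+2)$ cells of scale $s$. The sum is over the paths with $s\le|\pi|<r$ that project into its segment. Apply this to the maximal cells among the $\cE_r$ with $s\le r\le2^qs$. We get
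\[
s\,n_s\le\sum_{s\le r\le2^qs}r|\cE_r|+3\sum_{\pi:\ s\le|\pi|<2^qs}|\pi|.
\]
Summing over $s$ counts each term at most $q+1$ times.

\paragraph{Proof of (ii).}
Let $\cN_r$ consist of $o$, the ends of the long paths, and the projections on the skeleton of the sets $N_{r'}$ with $r\le r'\le64Kr$. A path $\pi$ is long only at scales $r\le|\pi|$. With Lemma~\ref{lem:tree}(a), this gives $\sum_rr|\cN_r|\lesssim\mst(d)$.

Call a vertex \emph{clean} if its $\rho$-distance from $\cN_r$ exceeds $3000Kr$. The set $\cN_r$ divides the skeleton into fewer than $|\cN_r|$ arcs. A vertex that is not clean projects to within $3000Kr$ of $\cN_r$. So $O(|\cN_r|)$ cells contain a vertex that is not clean.

Let $x$ be clean and $r\le s\le4Kr$. Apply Lemma~\ref{lem:tree}(b) with the least power of $16$ that is at least $s$. It shows that all clean vertices of $B(x,s)$ are within $\rho$-distance $672s$ of $x$. They therefore project into a subarc of length at most $1344s$ of one long path, and this subarc is more than $r$ from $\cN_r$. So they lie in at most $cs/r$ consecutive cells, whose union has diameter at most $cs$.

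In particular, $x$ is $r$-regular if all of $B(x,Kr)$ is clean. Thus a clean vertex that is not $r$-regular is within $Kr$ of one of the $O(|\cN_r|)$ cells above. The clean vertices within $Kr$ of one such cell are pairwise within $4Kr$, so they occupy at most $4cK$ cells. Hence $m_r\lesssim|\cN_r|$, which proves (ii). \qed

\section{Upper-bounding the Price of a Certificate}\label{sec:price}
In this section we prove Proposition~\ref{prop:price}, using the cell system of Proposition~\ref{prop:cells}. The following is immediate from the definition of regularity:
\begin{equation}\label{eq:few}
\text{the $r$-regular vertices of any ball of radius $Kr/2$ lie in at most $cK$ of the $r$-cells.}
\end{equation}

\paragraph{The Graph $W$.}
An $r$-cell $X$ adds at most $4r\,\omega(X)$ to $d(W)$. By (ii), the cells with a vertex that is not regular add $O(\mst(d))$ in total. Each edge $e$ is fitted by three scales, and by \eqref{eq:few} it is counted by $O(1)$ of the other cells at each of them. Hence
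\begin{equation}\label{eq:W}
d(W)\lesssim\mst(d)+d(E)/\Theta.
\end{equation}

\paragraph{The Graph $D$.}
Let $\cE_r$ be the set of $r$-cells with a vertex that is not $r$-good. By \eqref{eq:few}, the number of $r$-cells containing a regular vertex of load more than $M$ is at most $\frac{2cK}{M}\sum_{f:\,d(f)>r/4}\sqrt{d(f)/r}$. Since $\sum_{r<4d(f)}\sqrt{r\,d(f)}\lesssim d(f)$, property (ii) gives
\begin{equation}\label{eq:expensive}
\sum_rr|\cE_r|\lesssim\mst(d)+\eps^3d(E).
\end{equation}

Let $q=\lceil3\lambda\rceil$. Assign each bad edge $\{u,v\}$ to a scale $r$ that fits it and at which neither endpoint is good. Both endpoints then lie in cells of $\cE_r$. For $0\le j\le q$, let $u^j$ be the first vertex of the $(r/2^j)$-cell of $u$, and define $v^j$ likewise. Let $D_0$ be the sum of three graphs.
\begin{enumerate}
\item For each bad edge, take the pairs $\{u,u^q\}$ and $\{v,v^q\}$. Their total length is $O(\eps^3d(E))$.
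\item For each $s$-cell inside a member of some $\cE_r$ with $s<r\le2^qs$, join its first vertex to the first vertex of the $2s$-cell containing it. The total length is at most $6\sum_ss\,n_s$.
\item For each $r$, take the pairs $\{u^0,v^0\}$ of the bad edges assigned to $r$, with the weights from Theorem~\ref{thm:kw}. Their incidence vectors span at most $|\cE_r|$ dimensions, and each pair has length at most $8r$. The total length is at most $8\sum_rr|\cE_r|$.
\end{enumerate}
For a bad edge $e=\{u,v\}$, the vector $b_e$ is the sum of the $2q+3$ incidence vectors along the walk $u,u^q,\dots,u^0,v^0,\dots,v^q,v$. By the Cauchy--Schwarz inequality, $b_eb_e^\intercal\preceq L_D$ for $D=2(2q+3)D_0$. By (iii) and \eqref{eq:expensive},
\[
d(D)\lesssim\lambda^2\big(\mst(d)+\eps^3d(E)\big)\lesssim\lambda^2\mst(d)+\eps^2d(E).
\]
Together with (i) and \eqref{eq:W}, this proves Proposition~\ref{prop:price}. \qed

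\section{Construction of the Signing}\label{sec:sign}
In this section we prove Proposition~\ref{prop:sign}. Let $D_i,P_i,W_i$ be the parts of $\Phi_i$. Distances and balls refer to $d$ unless we say otherwise.

Let $H$ be the set of edges that are good for $d_i$ with probability at least $0.9$. Every other edge satisfies $b_eb_e^\intercal\preceq10\,\mE L_{D_i}$. By Lemma~\ref{lem:spectral}, the set $E\setminus H$ has a signing with error at most $4\eps E(S)+40\,\mE D_i(S)/\eps$. It remains to sign $H$ so that
\begin{equation}\label{eq:goal}
|\sigma_H(S)|\lesssim\eps E(S)+\lambda\Theta\,\mE P_i(S)+\eta\,\mE W_i(S)\qquad\text{for every cut.}
\end{equation}

\subsection{Narrow Cuts}
We begin with the tool that signs a single block. The \emph{terminals} of an edge set are the endpoints of its edges.

\begin{lemma}\label{lem:narrow}
Let $A$ be a set of $m\ge1$ edges, and let its terminals be ordered according to some probability distribution. Let $\tau(S)$ be the expected number of consecutive pairs separated by $S$. Call $S$ \emph{narrow} if $0<\tau(S)<3/2$.
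\begin{enumerate}
\item[(a)] There is a signing with $|\sigma_A(S)|\le7$ for all narrow $S$.
\item[(b)] There is a signing with $|\sigma_A(S)|\lesssim\log^{3/2}(2m)$ for all narrow $S$, and with $|\sigma_A(S)|\lesssim\sqrt{A(S)\tau(S)\log(2m)}$ for all $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By taking complements, we may consider only nonempty sets of terminals that avoid a fixed terminal. If two such sets $S,S'$ are neither nested nor disjoint, every order visits all four regions that they form. Then $\tau(S)+\tau(S')\ge3$. So the narrow sets are laminar.

Represent them by a rooted tree with at most $4m$ nodes, placing each terminal at the smallest set that contains it, or else at the root. Narrow sets correspond to tree edges. An edge of $A$ crosses exactly the narrow sets on the tree path between its endpoints. Part (a) now follows from Lemma~\ref{lem:paths}.

For (b), number the nodes in depth-first order, so that each subtree is an interval. Use $h=\lceil\log(4m)\rceil+1$ levels of dyadic intervals. For an edge $e$ with endpoints at nodes $u,v$, whose lowest common ancestor is $z$, and for a dyadic interval $I$, let
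\[
a_e(I)=\bone_I(u)+\bone_I(v)-2\cdot\bone_I(z).
\]
Then $\|a_e\|\le4\sqrt h$. The subtree of a narrow set $S$ is a disjoint union of at most $2h$ dyadic intervals. The sum of $a_e(I)$ over these intervals is $1$ if $e$ crosses $S$, and $0$ otherwise.

The vectors $\frac1{25}(\bone_e,\,a_e/\sqrt h)$ have norm less than $1/5$. For a large constant $\kappa$, consider the convex set of vectors $\xi$ that satisfy
\[
\Big|\sum_{e\text{ crossing }S}\xi_e\Big|\le\kappa\sqrt{A(S)\tau(S)h}\ \text{ for all }S,
\qquad
\Big|\sum_{I\text{ of }S}\xi_I\Big|\le\kappa h\ \text{ for narrow }S.
\]
A standard Gaussian vector violates one of these constraints with probability at most
\[
2\sum_Se^{-\kappa^2h\tau(S)/2}+8m\,e^{-\kappa^2h/4}.
\]
In a fixed order, a set is determined by the consecutive pairs that it separates. So Jensen's inequality bounds the sum over $S$ by $(1+e^{-\kappa^2h/2})^{2m}-1$. The probability is thus below $1/2$, and Theorem~\ref{thm:ban} gives (b).
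\end{proof}

\subsection{Construction of Blocks}
The \emph{scale} of an edge $e$ is the power of two $r$ with $r/2<d(e)\le r$. It fits $e$ in every $d_i$.

\begin{lemma}\label{lem:local}
Let $x$ be an endpoint of an edge of scale $r$ that is good for $d_i$.
\begin{enumerate}
\item[(a)] For $r\le s\le Kr/8$, the ball $B(x,s)$ lies in an interval of the $i$-th order that is contained in $B(x,8cs)$.
\item[(b)] The ball $B(x,Kr/8)$ is covered by $cK$ sets of diameter at most $6r$.
\item[(c)] At most $2M$ edges of scale at least $r$ have an endpoint in $B(x,Kr/8)$, and each has length at most $2M^2r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Some endpoint $x'$ of the edge is $r$-good for $d_i$. For $s\ge r$, the ball $B(x,s)$ lies in the $d_i$-ball of radius $4s$ around $x'$. Regularity of $x'$ gives (a) and (b). An edge $f$ in (c) adds $\sqrt{d_i(f)/r}>1/2$ to the load of $x'$, and this load is at most $M$.
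\end{proof}

\paragraph{Nodes.}
Fix a first endpoint of each edge. For each scale $r$, choose a maximal set of edges of $H$ of scale $r$ whose first endpoints are pairwise more than $6r$ apart. Each chosen edge starts a \emph{node} $v$, with scale $r_v=r$ and center $x_v$ at its first endpoint. Add every other edge of $H$ of scale $r$ to a node of that scale whose center is within $6r$ of its first endpoint.

The terminals of $v$ lie in $B(x_v,7r_v)$. By Lemma~\ref{lem:local}(c), the number $m(v)$ of its edges is at most $2M$. We call $v$ \emph{heavy} if $m(v)>\Theta$, and \emph{light} otherwise. We say that $v$ is \emph{straight for $i$} if the edge that started it is good for $d_i$. This has probability at least $0.9$.

\paragraph{Classes.}
By Lemma~\ref{lem:local}(b), the nodes of each scale $r$ can be colored with $cK$ colors so that centers of equal color are more than $Kr/8$ apart. Let $J=\lceil\log(KM^2)\rceil\lesssim\lambda$. Two nodes are in the same \emph{class} if they have the same color, the same value of $\log r_v$ modulo $J$, and are both heavy or both light. There are $O(\lambda)$ classes, and each scale occurs in $O(1)$ of them.

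From now on we work in one class. Distinct scales in it differ by a factor of at least $KM^2$. So Lemma~\ref{lem:local}(c) gives
\begin{equation}\label{eq:sep}
\text{if $r_w>r_v$, then no terminal of $w$ lies in $B(x_v,Kr_v/8)$.}
\end{equation}

\paragraph{Regions.}
We define sets $Q_v\subseteq Q_v^+$ in increasing order of scale. The \emph{region} $Q_v$ is the union of $B(x_v,Rr_v)$ and all sets $Q_w^+$ with $r_w<r_v$ that meet this ball. The set $Q_v^+$ is defined in the same way from $B(x_v,R'r_v)$. The following hold by induction.
\begin{itemize}
\item $Q_v\subseteq B(x_v,2Rr_v)$ and $Q_v^+\subseteq B(x_v,2R'r_v)$, since each added set has diameter at most $r_v$. In particular, the sets $Q_v^+$ of one scale are disjoint.
\item If $r_w<r_v$ and $Q_w^+$ meets $Q_v$, then $Q_w^+\subseteq Q_v$; the same holds with $Q_v^+$ in place of $Q_v$. Indeed, the sets $Q^+$ of smaller scales are laminar. So $Q_w^+$ either meets the defining ball or lies in one of the added sets.
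\end{itemize}
Call $w$ a \emph{descendant} of $v$ if $r_w<r_v$ and $Q_w^+\subseteq Q_v$. This defines a forest, and nodes whose regions share a vertex form a chain in it.

If $v$ is straight for $i$, then Lemma~\ref{lem:local}(a) with $s=7r_v$ shows that
\begin{equation}\label{eq:span}
\text{the interval of the $i$-th order spanned by the terminals of $v$ lies in $Q_v$.}
\end{equation}

\paragraph{Blocks.}
We cut the forest into subtrees, called \emph{blocks}, from the top down. Each root starts a block. A node joins the block of its parent if the nodes from the top of that block to the parent have fewer than $\Theta$ edges in total. Otherwise it starts a \emph{child block}.

In a heavy class, every block is a single node. In a light class, a chain of nodes within a block has fewer than $2\Theta$ edges. In both cases, the nodes from the top of a block to the parent of the top of a child block have at least $\Theta$ edges.

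We identify a block $A$ with its set of edges. We write $Q_A$ for the region of its top node, and call $A$ straight for $i$ if its top node is. All terminals of $A$ lie in $Q_A$.

Let $t_A^i(S)$ be the number of consecutive pairs of terminals of $A$, in the $i$-th order, that $S$ separates. Define
\[
\tau_A(S)=\mE\big[t_A^i(S)\mid A\text{ is straight for }i\big].
\]
We sign $A$ by Lemma~\ref{lem:narrow} for this conditional distribution. We use part (a) in a light class and part (b) in a heavy class.

\begin{lemma}\label{lem:block}
For every block $A$ and every cut $S$ with $A(S)>0$,
\[
|\sigma_A(S)|\lesssim\eta+\eps A(S)+\Theta\,\mE\big[(t_A^i(S)-1)^+\cdot\bone\{A\text{ is straight for }i\}\big].
\]
\end{lemma}
\begin{proof}
A heavy block has at most $2M$ edges. So in both kinds of class the error is $O(\eta)$ if $S$ is narrow. Otherwise $\tau_A(S)\le3(\tau_A(S)-1)$, and it suffices to prove $|\sigma_A(S)|\lesssim\eps A(S)+\Theta\tau_A(S)$.

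For a heavy block, this follows from $\sqrt{A(S)\tau_A(S)\lambda}\le\eps A(S)+\lambda\tau_A(S)/\eps$.

For a light block, we show that $A(S)\lesssim\Theta\tau_A(S)$. Condition on $A$ being straight. An edge of $A$ that crosses $S$ belongs to a straight node $w$ with probability at least $0.8$. In that case one of the $t_A^i(S)$ separated pairs lies between its endpoints, and hence in $Q_w$ by \eqref{eq:span}. The nodes of $A$ whose regions contain a given pair form a chain, so they have fewer than $2\Theta$ edges. Thus $0.8A(S)\le2\Theta\tau_A(S)$.
\end{proof}

\subsection{Charging Argument for Extra Crossings}

\begin{lemma}\label{lem:extra}
For every $i$ and $S$, the sum of $(t_A^i(S)-1)^+$ over the blocks $A$ of a class that are straight for $i$ is at most $2P_i(S)$.
\end{lemma}
\begin{proof}
A \emph{run} is a maximal interval of the $i$-th order that lies on one side of $S$. A straight block \emph{charges} a run if the run contains one of its terminals and lies inside the interval spanned by its terminals, without containing either end of that interval. A block $A$ charges at least $t_A^i(S)-1$ runs. The first run of the order is never charged, and there are $P_i(S)$ others. So it suffices to show that each run $I$ is charged at most twice.

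Call a node $v$ \emph{large} if $\diam(I)\le32cRr_v$. Let $v_1,v_2,\dots$ be the large nodes whose regions meet $I$, in increasing order of scale. For each of them,
\[
I\subseteq B(x_{v_j},R'r_{v_j})\subseteq Q_{v_j}^+.
\]
So their scales are distinct, and each is a descendant of the next. In particular, $I\subseteq Q_{v_2}$ if $v_2$ exists.

Suppose that $A$ charges $I$, through a terminal $u\in I$ of a node $w$ of $A$. Let $v$ be the top node of $A$. Lemma~\ref{lem:local}(a) with $s=2Rr_v$ shows that $v$ is large. Since $u\in Q_v$, we have $v=v_j$ for some $j$.

If $j=1$, then $A$ contains $v_1$. If $j\ge2$, then $u\in Q_{v_1}^+$ and \eqref{eq:sep} give $r_w\le r_{v_1}$. Since $u\in Q_w\cap Q_{v_2}$, the node $w$ is a descendant of $v_2$. So $v_2$ lies between $w$ and $v$, and $A$ contains $v_2$. Hence only the blocks of $v_1$ and $v_2$ can charge $I$.
\end{proof}

\subsection{Charging Argument for the Number of Blocks}
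Let $W_i'$ be the part of $W_i$ that comes from the scales occurring in the class.

\begin{lemma}\label{lem:count}
The number of blocks $A$ of a class with $A(S)>0$ is $O(\mE P_i(S)+\mE W_i'(S))$.
\end{lemma}
\begin{proof}
In each such block, choose an edge that crosses $S$. Its node is straight with probability at least $0.9$. So it suffices to fix $i$ and show that at most $8P_i(S)+W_i'(S)$ of the chosen edges belong to nodes that are straight for $i$.

Let $Y$ be the set of endpoints of the edges of $P_i$ that cross $S$. A block $A$ with $Y\cap Q_A\ne\emptyset$ is \emph{passive} if $Y\cap Q_A=Y\cap Q_{A'}$ for some child block $A'$, and \emph{active} otherwise. The sets $Y\cap Q_A$ of the active blocks are distinct and laminar. So there are at most $2|Y|\le4P_i(S)$ active blocks.

Let $\{a,b\}$ be the chosen edge of a block $A$, and suppose that its node $w$ is straight. By \eqref{eq:span}, the interval $[a,b]$ lies in $Q_w\subseteq Q_A$, and it meets $Y$. So $A$ is active or passive. At most $8P_i(S)$ blocks are active, or are passive with $A'$ active. In the remaining case there are a child $A'$ of $A$ and a child $A''$ of $A'$ with
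\[
Y\cap Q_A=Y\cap Q_{A'}=Y\cap Q_{A''}.
\]
Since $Q_{A'}$ meets $Q_w$, the top of $A'$ is a descendant of $w$.

Let $v$ be any node on the path from the top of $A'$ to the parent of the top of $A''$, and put $r=r_v$. We claim that some $r$-cell $X$ of the $i$-th system meets $Q_v$ and gives weight $\omega(X)$ in $W_i$ to a pair separated by $S$.

The $r$-cells of $a$ and $b$ have diameter at most $6r$. So they lie in $Q_w$, and by \eqref{eq:sep} they avoid $Q_v$, which contains $Y\cap Q_A$. Each of these two cells therefore lies on one side of $S$. Walk from the cell of $a$ to the cell of $b$ through the first and last vertices of the cells in between. Some step crosses $S$, and there are two cases.
\begin{itemize}
\item The step joins the two ends of a cell $X$. Then $X$ contains a vertex of $Y\cap Q_A\subseteq Q_v$.
\item The step joins the last vertex of a cell $X$ to its successor. Then both vertices lie in $Y\cap Q_A\subseteq Q_{A''}\subseteq Q_v$. The $d_i$-diameter of $Q_{A''}$ is at most $8Rr/(KM^2)\le r$, so the pair receives weight $\omega(X)$.
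\end{itemize}
This proves the claim.

Since $X$ meets $Q_v$, every edge of $v$ has an endpoint within $d_i$-distance $Kr/2$ of $X$. Therefore $\omega(X)\ge\min\{1,m(v)/\Theta\}$. The nodes $v$ on the path have at least $\Theta$ edges in total, so together they account for weight at least $1$ in $W_i'(S)$.

No weight is counted twice. Different blocks $A$ give different blocks $A'$, and hence different nodes $v$. An $r$-cell cannot meet the regions of two nodes of scale $r$, since these regions are more than $6r$ apart. So the remaining case occurs for at most $W_i'(S)$ blocks.
\end{proof}

Finally, sum Lemma~\ref{lem:block} over the blocks of one class, using Lemmas~\ref{lem:extra} and~\ref{lem:count}. The error of the class on $S$ is at most a constant times
\[
\eps\sum_AA(S)+\Theta\,\mE P_i(S)+\eta\,\mE W_i'(S).
\]
There are $O(\lambda)$ classes, and each scale occurs in $O(1)$ of them. Summing over the classes gives \eqref{eq:goal} and completes the proof of Proposition~\ref{prop:sign}. \qed

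\begin{thebibliography}{AGMOS10}\small
\bibitem[AGMOS10]{AGMOS10} A. Asadpour, M. Goemans, A. M\k{a}dry, S. Oveis Gharan, and A. Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. SODA, 2010.
\bibitem[AO15]{AO15} N. Anari and S. Oveis Gharan. Effective-resistance-reducing flows, spectrally thin trees, and asymmetric TSP. FOCS, 2015.
\bibitem[Ban98]{Ban98} W. Banaszczyk. Balancing vectors and Gaussian measures of $n$-dimensional convex bodies. \emph{Random Structures Algorithms} 12, 1998.
\bibitem[BJY04]{BJY04} J. Bang-Jensen and A. Yeo. Decomposing $k$-arc-strong tournaments into strong spanning subdigraphs. \emph{Combinatorica} 24, 2004.
\bibitem[BPRS13]{BPRS13} B. Bollob\'as, D. Pritchard, T. Rothvo\ss, and A. Scott. Cover-decomposition and polychromatic numbers. \emph{SIAM J. Discrete Math.} 27, 2013.
\bibitem[CW18]{CW18} S. Chechik and C. Wulff-Nilsen. Near-optimal light spanners. \emph{ACM Trans. Algorithms} 14, 2018.
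\bibitem[Deb56]{Deb56} G. Debreu. Market equilibrium. \emph{Proc. Nat. Acad. Sci. USA} 42, 1956.
\bibitem[HO14]{HO14} N. Harvey and N. Olver. Pipage rounding, pessimistic estimators and matrix concentration. SODA, 2014.
\bibitem[Jon90]{Jon90} P. Jones. Rectifiable sets and the traveling salesman problem. \emph{Invent. Math.} 102, 1990.
\bibitem[Kar99]{Kar99} D. Karger. Random sampling in cut, flow, and network design problems. \emph{Math. Oper. Res.} 24, 1999.
\bibitem[KLS20]{KLS20} R. Kyng, K. Luh, and Z. Song. Four deviations suffice for rank 1 matrices. \emph{Adv. Math.} 375, 2020.
\bibitem[KOY26]{KOY26} N. Klein, N. Olver, and Z. S. Yeoh. Removing spanning trees better than Nash-Williams. arXiv:2612.02321, 2026.
\bibitem[KPP14]{KPP14} J. K\"onemann, O. Parekh, and D. Pritchard. Multicommodity flow in trees: packing via covering and iterated relaxation. \emph{Algorithmica} 68, 2014.
\bibitem[KW60]{KW60} J. Kiefer and J. Wolfowitz. The equivalence of two extremum problems. \emph{Canad. J. Math.} 12, 1960.
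\bibitem[LSV86]{LSV86} L. Lov\'asz, J. Spencer, and K. Vesztergombi. Discrepancy of set-systems and matrices. \emph{European J. Combin.} 7, 1986.
\bibitem[MSS15]{MSS15} A. Marcus, D. Spielman, and N. Srivastava. Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem. \emph{Ann. of Math.} 182, 2015.
\bibitem[Ope26a]{Ope26a} OpenAI. The strong thin tree conjecture. Preprint, \texttt{github.com/openai/math}, 2026.
\bibitem[Ope26b]{Ope26b} OpenAI. A polynomial-time construction of strong thin trees. Preprint, \texttt{github.com/openai/math}, 2026.
\end{thebibliography}

\appendix
\section{Missing Proofs of Section~\ref{sec:intro}}\label{app}

\paragraph{The Lower Bound.}
The argument is standard. Fix a signing of the complete graph on $k+1$ vertices, and divide the vertices into two nearly equal parts $U,U'$. For a uniformly random $S\subseteq U$, the signed sum of the edges from $S$ to any vertex of $U'$ has expected absolute value $\Omega(\sqrt k)$. So there are $S\subseteq U$ and $S'\subseteq U'$ such that the signed sum between them has absolute value $\Omega(k^{3/2})$. Twice this sum equals $\sigma_E(S)+\sigma_E(S')-\sigma_E(S\cup S')$. Hence some cut has error $\Omega(k^{3/2})$, while every cut has at most $k^2$ edges.

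\begin{proof}[Proof of Corollary~\ref{cor}]
(a) For bounded $k$ take $F=\emptyset$. For large $k$ we round one bit at a time, as in \cite{LSV86}. There are finitely many sets $F$, so by approximating $x$ from above we may assume that its entries are dyadic rationals.

For $j$ decreasing to $1$, let $E_j$ be the set of edges whose current value is an odd multiple of $2^{-j}$. Sign $E_j$ by Theorem~\ref{thm:tech}, with $Z=x/k$ for the original $x$ and with $\eps=2^{-j/2}\gamma(k)$. Then add $2^{-j}\sigma_e$ to the value of each $e\in E_j$.

As long as every cut has current value at most $2x(S)$, we have $2^{-j}E_j(S)\le2x(S)$. The step then changes the value of $S$ by $O(2^{-j/2}j^{5/2}\gamma(k))\,x(S)$. These changes sum to $O(\gamma(k))\,x(S)\le x(S)$, so the condition holds throughout. The final vector lies in $\{0,1\}^E$.

(b) Apply Theorem~\ref{thm:main} recursively to depth $\log p$. By induction, the parts at depth $j$ are $k/2^{j+1}$-edge-connected, so splitting them adds a relative error of $O(\gamma(k/2^j))$. These errors grow geometrically with $j$ and sum to $O(\gamma(k/p))$. This is less than $1/4$ when $k/p$ is large, which justifies the induction.

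(c) Let $a=\lceil C\sqrt{k_1}\log^{5/4}(2k_1)\rceil$ for a large constant $C$, and let $G$ be $k$-edge-connected with $k=k_1+k_2+2a$. Apply (a) to the constant vector $(k_1+a)/k$. The error on a cut $S$ is at most
\[
O\big((k_1+a)\,\gamma(k_1+a)\big)\,E(S)/k\le a\,E(S)/k.
\]
So $F(S)\ge k_1E(S)/k\ge k_1$ and $E(S)-F(S)\ge k_2E(S)/k\ge k_2$.
\end{proof}

\end{document}
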